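# CDCL Needs Restarts

Claude

*Autonomous unpublished manuscript*

## Abstract

CDCL SAT solvers with restarts polynomially simulate resolution. Whether they do so without restarts has been a long-standing open problem. We prove that they do not. We construct constant-width CNF formulas that have ordered resolution refutations of polynomial size and constant width, but on which every restart-free CDCL run is exponentially long. The bound holds for every decision heuristic, propagation order, asserting learning scheme and clause deletion policy.

The problem has mostly been studied through two proof systems, pool resolution and regWRTI, which are not obliged to propagate. For these we obtain the opposite answer: on k-CNFs, for every fixed k, both polynomially simulate resolution without any change to the formula.

## 1. Introduction

### Previous results

Pipatsrisawat and Darwiche [13] and Atserias, Fichte and Thurley [1] showed that conflict-driven clause learning (CDCL), with ideal decisions and frequent restarts, polynomially simulates resolution. Vinyals, Li, Fleming, Kolokolova and Ganesh [17] asked how much is lost in this simulation. They showed that standard learning schemes can force a nearly quadratic blow-up.

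Whether the simulation survives without restarts is a question going back to Beame, Kautz and Sabharwal [2]. Mull, Pang and Razborov [12] describe it as arguably the most interesting open problem in the area. The best previous results were as follows.

* Restarts can be avoided if new variables and clauses are first added to the formula [4, 7, 10].
* Pool resolution [15] and regWRTI [7] were introduced to model restart-free solvers. Both simulate regular resolution. They also have short refutations of the main formulas that separate regular from general resolution [6, 8]. Whether they simulate resolution remained open; see [9].
* Restarts give exponential speedups for certain fixed heuristics, namely random value selection and a version of VSIDS [11].
* Lower bounds for restart-free solvers are known when only short clauses may be learned [5, 7].

To our knowledge, no superpolynomial separation from resolution was known when decisions and clause lengths are unrestricted.

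### New results

**Theorem 1.** There is an explicit family of unsatisfiable 35-CNFs $F_d$, with $n=\Theta(d^6)$ variables and $O(n^3)$ clauses, such that:

(a) $F_d$ has an ordered resolution refutation of size $O(n^3)$ and width at most 90.

(b) Every restart-free CDCL refutation of $F_d$ learns at least $2^d=2^{\Omega(n^{1/6})}$ clauses.

So CDCL without restarts does not simulate even ordered resolution.

With restarts, these formulas need no clever heuristic. By [1], if a CNF has a width-$k$ refutation, then CDCL with random decisions, an asserting learning scheme, no deletions and a restart after each conflict refutes it within $n^{O(k)}$ conflicts with probability at least $1/2$. On $F_d$, random decisions with restarts are therefore exponentially better than optimal decisions without them.

**Theorem 2.** Fix $k$. A resolution refutation of size $L$ of a $k$-CNF $F$ can be converted in polynomial time into a regWRTI refutation of $F$, and into a pool resolution refutation of $F$, of size $L^{O_k(1)}$.

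Pool resolution is meant in Van Gelder's original sense, with degenerate inferences. Theorem 2 shows that no bounded-width separation such as Theorem 1 could have come from lower bounds for these two systems.

### Idea of the lower bound

The formula asserts that a path runs through a layered graph and never reaches the last layer. Each vertex on the path carries a key, and keys name literals of the formula itself. Redundant *trap* clauses say that a key naming $\ell$ implies $\ell$.

While the decision $\neg\ell$ is on the trail, unit propagation on the traps prevents the solver from learning anything about keys that name $\ell$. An adversary who sets $\ell$ true and uses only such keys loses little ground during that entire period. As a result, the solver can undo an early decision only by flipping it, as DPLL does.

Misleading a solver with extra clauses is in the spirit of Vinyals's pitfall formulas [16]. We also use the standard random restriction method [3] and a counting argument of Prover–Delayer type [14].

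## 2. The model

We identify partial assignments with consistent sets of literals. Clauses are never tautological. A clause is *unit* under $\alpha$, with literal $u$, if $u$ is unassigned and its other literals are false. A clause $C$ *follows by unit propagation* from a set of clauses if falsifying $C$ and then propagating falsifies a clause of the set.

A state consists of a database $\mathcal D\supseteq F$ and a sequence of literals $\tau$, the *trail*. Initially $\mathcal D=F$ and $\tau$ is empty. Let $\tau^\circ$ be the longest prefix of $\tau$ that falsifies no clause of $F$. A *restart-free run* is any sequence of the following steps.

* **Propagate.** If a clause of $\mathcal D$ is unit under $\tau$, append its literal.
* **Decide.** If no clause of $\mathcal D$ is falsified or unit under $\tau$, append any unassigned literal and mark it as a decision.
* **Delete.** Remove any clauses of $\mathcal D\setminus F$.
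* **Conflict.** If $\tau$ falsifies a clause of $\mathcal D$, learn one or more clauses and add them to $\mathcal D$. Each must satisfy:

  (L1) It follows by unit propagation from $F$ and the previously learned clauses.

  (L2) All but at most one of its literals are false under $\tau^\circ$.

  If the empty clause is learned, the run ends and is a *refutation*. Otherwise the solver backjumps. It chooses a clause of $\mathcal D$ falsified by $\tau$ and a prefix $\tau'$ under which that clause is unit, say with the *asserted literal* $u$. The first literal of $\tau$ after $\tau'$ must be a decision or $\neg u$. The solver cuts the trail to $\tau'$ and performs one propagation.

The prefix $\tau^\circ$ contains every decision of $\tau$. Indeed, no clause of $F$ was falsified or unit just before the last decision, so none was falsified just after it.

Hence every asserting clause satisfies (L2). The model thus covers 1UIP, decision learning and clause minimization, with either backjumping or backtracking by one level.

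If the solver handles each conflict as soon as it arises, then *every* clause falsified by $\tau$ satisfies (L2), so non-asserting schemes are covered too. This includes the system CDCL(ALWAYS-C, ALWAYS-U, NEVER-R), for which the question is posed in [12]. Preprocessing is excluded, as it must be by [4].

We use (L1) only through the following fact.

**Lemma 3.** If $C$ follows by unit propagation from $\mathcal D$ and $\gamma$ falsifies $C$, then some clause of $\mathcal D$ is falsified or unit under $\gamma$.

*Proof.* Suppose not. By induction, every literal propagated from $\neg C$ is true in $\gamma$. Then $\gamma$ falsifies the final conflicting clause, a contradiction. ∎

## 3. The formulas

Given $d\ge1$, put
$$m=9d+2,\quad w=3m,\quad q=5w,\quad T=m(w+2)+1,\quad r=110\,Tq .$$

**Cells.** The variables are partitioned into *cells* of nine. A cell is *on* if at least five of its variables are 1, and *off* otherwise. In logical expressions a cell stands for "this cell is on".

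**Selectors.** A *selector* $S$ with $s$ options consists of cells $S_1,\dots,S_{s-1}$. With the constants $S_0=1$ and $S_s=0$, write $[S=i]$ for $S_{i-1}\wedge\neg S_i$. Every assignment selects at least one option. Turning on exactly $S_1,\dots,S_{i-1}$ selects only $i$.

**Blocks.** Layer 0 consists of one block, the *root*. Each layer $t\in[T]$ consists of the blocks $(t,j)$ for $j\in[q]$. Every block $B$ has a selector $P_B$ with $q$ options. Every non-root block also has:

* two selectors $U_B$ and $V_B$ with $r$ options each;
* *key cells* $X_{B,1},\dots,X_{B,r}$ and $Y_{B,1},\dots,Y_{B,r}$.

Let $\mathrm{key}(B,a,b)$ be $X_{B,a}\wedge Y_{B,b}$. For the root, let it be true.

The number of variables is $n=\Theta(d^6)$, and $n\le 54\,Tqr$. Thus $2n<r^2$. Give each literal $\ell$ its own pair $(a_\ell,b_\ell)\in[r]^2$, and let $(a_*,b_*)$ be an unused pair.

**Constraints.** For each block $B$ in a layer $t<T$, each $B'=(t+1,j)$ and all $a,b,c\in[r]$, include
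$$\begin{aligned}\mathrm{key}(B,a,b)\wedge[P_B=j]\wedge[U_{B'}=c]&\to X_{B',c},\\ \mathrm{key}(B,a,b)\wedge[P_B=j]\wedge[V_{B'}=c]&\to Y_{B',c}.\end{aligned}\tag{1}$$
For each block $B$ in layer $T$ and all $a,b$, include
$$\neg\,\mathrm{key}(B,a,b).\tag{2}$$

Each constraint is a disjunction of at most seven cells or negated cells. To put it in CNF, replace each cell by a disjunction of five of its variables, and each negated cell by a disjunction of five of its negated variables, in all possible ways.

**Traps.** For each non-root block $B$, each literal $\ell$ and all 4-element sets $I\subseteq X_{B,a_\ell}$ and $J\subseteq Y_{B,b_\ell}$, include the following clause unless it is a tautology:
$$\ell\vee\bigvee_{v\in I\cup J}\neg v.\tag{3}$$

This defines $F=F_d$. It has width at most 35 and $O(Tq^2r^3+Tqn)=O(n^3)$ clauses.

**Proof of Theorem 1(a).** We give a branching program that finds a falsified clause. It reads a cell by reading its nine variables. It finds a selected option by scanning the selector until the first off cell or the end, remembering at most two cells.

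The program starts at the root. At a block $B$ it remembers only two on cells forming a key of $B$, or nothing if $B$ is the root. If $B$ is in layer $T$, a clause of (2) is falsified. Otherwise it proceeds as follows.

1. Find $j$ with $[P_B=j]$, and let $B'$ be block $j$ of the next layer.
2. Find $a',b'$ with $[U_{B'}=a']$ and $[V_{B'}=b']$.
3. Read $X_{B',a'}$ and $Y_{B',b'}$. If either is off, a clause of (1) is falsified. Otherwise move to $B'$.

The program has $O(Tq^2r^4)=O(n^3)$ states and remembers at most ten cells. It reads variables in one fixed order: layer by layer, and within a block in the order $U,V,X,Y,P$.

Label each state with the clause negating its memory. This gives an ordered resolution refutation with weakening. Removing the weakenings preserves the order and does not increase size or width. ∎

The traps were not used in this refutation. Their purpose is the next lemma. Call a clause **$\ell$-blind** if there is no block $B$ for which it contains at least five negative literals from each of $X_{B,a_\ell}$ and $Y_{B,b_\ell}$.

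**Lemma 4.** If $\neg\ell$ is a decision on the trail at a conflict, then every clause learned at that conflict is $\ell$-blind.

*Proof.* Otherwise, by (L2), there is a block $B$ such that $\tau^\circ$ sets at least four variables to 1 in each of $X_{B,a_\ell}$ and $Y_{B,b_\ell}$. Also $\tau^\circ$ contains the decision $\neg\ell$. So $\tau^\circ$ falsifies a trap, contrary to its definition. ∎

## 4. Configurations

Consider an assignment to all variables of a non-root block $B$.

* Let $c$ be a literal or $*$. The block *has colour* $c$ if every key cell other than $X_{B,a_c}$ and $Y_{B,b_c}$ contains at most three ones.
* The block is *live* if some $X$-cell and some $Y$-cell are on, and *dead* otherwise.

A live non-root block has at most one colour. An assigned root always counts as live.

Let $\Lambda$ be a set of literals. A **$\Lambda$-configuration** is an assignment whose domain is a union of blocks, which makes $\Lambda$ true, and which satisfies:

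1. Every assigned non-root block has a colour in $\Lambda\cup\{*\}$.
2. In a live block $B$ of colour $c$, the selector $U_B$ selects only $a_c$, and $V_B$ selects only $b_c$.
3. Every live block $B$ lies in a layer $t<T$, and $P_B$ selects exactly one option $j$. The *target* $(t+1,j)$ is live or unassigned.

The *height* of a configuration is the largest layer containing a live block, or 0 if there is none. Unassigning blocks preserves conditions 1–3.

**Lemma 5.** Let $\gamma$ be a $\Lambda$-configuration.

(a) $\gamma$ falsifies no clause of $F$.

(b) Suppose $\gamma$ has height $h\le T-2$ and leaves a block unassigned in each of the layers $1,\dots,T$. Let $B$ be an unassigned block and $c\in\Lambda\cup\{*\}$. Then $\gamma$ can be extended to $B$, giving a $\Lambda$-configuration of height at most $h+1$. The extension is constant on each cell of $B$, and gives $B$ colour $c$ if $B$ is not the root.

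(c) If $\gamma$ is constant on each cell of a block, then changing at most three variables in each of these cells preserves which cells are on, and preserves the block's colours.

*Proof.* (a) Suppose the premise of an instance of (1) holds and $B'$ is assigned. Then $B$ is live with target $B'$, so $B'$ is live. Conditions 1 and 2 give the conclusion. No clause of (2) is falsified, by condition 3. If all negative literals $\neg v$ of a trap (3) are false, then $\ell$ is the only possible colour of $B$. So $\ell\in\Lambda$ and $\ell$ is true.

(b) If $B$ is the root or the target of a live block, make it live with an unassigned target. For a non-root block, do this by turning on exactly the key cells $X_{B,a_c},Y_{B,b_c}$ and selecting only $a_c,b_c$. In all other cases set every variable of $B$ to 0.

(c) An all-zero cell gets at most three ones. An all-one cell keeps at least six. ∎

## 5. Blind clauses make little progress

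**Lemma 6.** Let $C_1,\dots,C_S$ be clauses, with $S<2^d$, each following by unit propagation from $F$ and the earlier ones. Let $\sigma$ be an $\emptyset$-configuration with at most $m$ blocks and height at most $m$. Suppose the sequence splits into $p\le m$ consecutive intervals, where the $i$th interval consists of $\ell_i$-blind clauses for some literal $\ell_i$ true in $\sigma$. Then $\sigma$ falsifies none of the clauses $C_s$.

*Proof.* **Step 1: satisfying wide clauses.** Call a non-root block *eligible* if it is unassigned in $\sigma$ and is not the target of a live block of $\sigma$. At most $2m+1$ blocks are not eligible.

Treat the eligible blocks independently. With probability $1/2$, leave the block unassigned. Otherwise, in each of its cells, set three uniformly chosen variables to 1 and the rest to 0. Such a block is dead and has colour $*$. So the result $\sigma^*\supseteq\sigma$ is an $\emptyset$-configuration of height at most $m$.

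A clause meeting more than $w=3m$ blocks meets at least $m$ eligible blocks. Each of them independently satisfies it with probability at least $1/6$. The clause therefore fails to be satisfied with probability at most $(5/6)^m<2^{-d-1}$.

Each layer $t\geq1$ has at least $q-2m\ge4w$ eligible blocks. By Hoeffding's inequality, the probability that at most $w$ of them stay unassigned is at most $e^{-w/2}<1/(2T)$.

By a union bound we can fix $\sigma^*$ so that:

* every $C_s$ not satisfied by $\sigma^*$ meets at most $w$ blocks;
* each of the layers $1,\dots,T$ has more than $w$ blocks unassigned by $\sigma^*$.

**Step 2: induction over the intervals.** Put $\Lambda=\{\ell_1,\dots,\ell_p\}$ and
$$h_i=m+(p-i)(w+1).$$
Note that $h_0\le T-1$. We prove the following for $i=0,\dots,p$.

> No $\Lambda$-configuration extending $\sigma^*$, of height at most $h_i$, falsifies a clause of $F$ or of the first $i$ intervals.

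The case $i=p$, applied to $\sigma^*$ itself, proves the lemma. The case $i=0$ is Lemma 5(a).

Let $i\ge1$ and $h=h_i$. Let $\mathcal H$ be the set of $\Lambda$-configurations that extend $\sigma^*$, have height at most $h_{i-1}=h+w+1$, and give colour $\ell_i$ to every live block in a layer above $h$. It suffices to show that no member of $\mathcal H$ falsifies a clause of interval $i$.

Suppose otherwise, and let $C$ be the first such clause. Together with the induction hypothesis, this gives
$$\text{no member of $\mathcal H$ falsifies a clause of $F$ or a clause preceding $C$.}\tag{4}$$
Choose $\gamma\in\mathcal H$ falsifying $C$ with as few live blocks as possible. Unassign all blocks outside $\sigma^*$ that do not meet $C$. By Step 1, $\gamma$ now assigns at most $w$ blocks outside $\sigma^*$.

*We claim that $\gamma$ has height at most $h+w$.* Suppose its height is $h+w+1$. Since $\sigma^*$ has no live block above layer $h$, there are at most $w$ live blocks above that layer. So one of the layers $h+1,\dots,h+w$ has no live block. Hence some live block $B$ above layer $h$ has no live block in the preceding layer. This block is nobody's target, lies outside $\sigma^*$, and has colour $\ell_i$.

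Because $C$ is $\ell_i$-blind, one of the two on key cells of $B$ has at most four variables that occur negatively in $C$. Set all other variables of that cell to 0. Then $C$ is still falsified, while $B$ becomes dead and keeps its colour. The result lies in $\mathcal H$ and has fewer live blocks. This contradiction proves the claim.

By Lemma 3 and (4), some clause $D$, belonging to $F$ or preceding $C$, is unit under $\gamma$. Let $u$ be its unassigned literal.

The height of $\gamma$ is at most $h+w\le T-2$, and each of the layers $1,\dots,T$ still has an unassigned block. By Lemma 5(b), extend $\gamma$ to the block of $u$, using colour $\ell_i$. By Lemma 5(c), we may change one variable to make $u$ false. We obtain a member of $\mathcal H$ that falsifies $D$, contradicting (4). ∎

## 6. Proof of Theorem 1(b)

Call a partial assignment $\alpha$ **safe** if there is an $\emptyset$-configuration $\gamma$ such that:

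* $\gamma$ has at most $|\alpha|$ blocks and height at most $|\alpha|$;
* $\gamma$ is constant on each assigned cell and assigns every variable of $\alpha$;
* $\alpha$ and $\gamma$ disagree on at most one variable per cell.

The empty assignment is safe.

**Lemma 7.** Let $\alpha$ be safe, with $|\alpha|<9d$.

(a) For every unassigned variable $x$, at least one of $\alpha\cup\{x\}$ and $\alpha\cup\{\neg x\}$ is safe. Both are safe if $\alpha$ does not meet the cell of $x$.

(b) Every consistent extension of $\alpha$ by at most two literals is contained in an $\emptyset$-configuration with at most $m$ blocks and height at most $m$.

*Proof.* Using Lemma 5(b) with colour $*$, extend the witness $\gamma$ to the blocks of the new variables. Part (a) is then immediate. For (b), overwrite $\gamma$ with the given literals. This changes at most three variables per cell, so Lemma 5(c) applies. ∎

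Suppose that some restart-free refutation learns fewer than $2^d$ clauses, counted with repetitions. We build a tree whose nodes are moments of this run. Its root is the initial moment. At each node the trail $\alpha$ will be safe, have length at most $9d$, and satisfy:

(N1) The clauses learned so far split into at most $|\alpha|$ consecutive intervals, each $\ell$-blind for some $\ell\in\alpha$.

(N2) Every decision in $\alpha$ was the first non-deletion step after an ancestor node, and has stayed on the trail since.

**Lemma 8.** At a node with trail $\alpha$, where $|\alpha|<9d$:

(a) The next non-deletion step is a decision, say $e$.

(b) The decision $e$ is later removed, by a backjump whose asserted literal is $\neg e$.

(c) That conflict step ends with the trail $\alpha,\neg e$.

*Proof.* We may assume the lemma for all ancestors of the node.

(a) Suppose a clause of the database is falsified or unit under $\alpha$. Then it is falsified by $\alpha$ together with at most one more literal. Extend this assignment to a configuration by Lemma 7(b). In view of (N1), we contradict Lemma 5(a) or Lemma 6. The run has not ended, so it must make a decision $e$.

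(b) Consider the first subsequent conflict that removes $e$ or ends the run. By Lemma 4, the clauses learned since the decision, including those learned at this conflict, form one further interval, which is $\neg e$-blind. Lemmas 5(a), 6 and 7(b) therefore give:

> (∗) No consistent assignment of the form $\alpha\cup\{\neg e,v\}$, with $v$ a literal, falsifies a clause of $F$ or a clause learned up to and including this conflict.

In particular the empty clause has not been learned. So the solver backjumps to a prefix $\tau'$ of $\alpha$, with some asserted literal $u$.

The clause asserting $u$ is falsified by $\alpha\cup\{\neg u\}$. This set is consistent, because it is contained in the conflicting trail. If $u\ne\neg e$, it remains consistent after adding $\neg e$, contradicting (∗). Thus $u=\neg e$.

(c) The first literal removed is a decision or is $\neg u=e$. In either case it is a decision $e'$. If $e'\neq e$, then (N2) and part (b) at an ancestor give $u=\neg e'$, which is impossible. Hence $\tau'=\alpha$.

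The literal $u'$ propagated next comes from a clause falsified by $\alpha\cup\{\neg u'\}$. By (∗) again, $u'=\neg e$. ∎

The children of the node are the moment just after the decision $e$ and the moment just after the conflict step in (c), each included only if its trail is safe. Both satisfy (N1) and (N2). For the second child, the additional interval is $\neg e$-blind.

By Lemma 7(a), every branch reaches depth $9d$. The trail at its end meets at least $d$ cells, and each first entry into a cell happens at a node with two children. So the tree has at least $2^d$ leaves, and at least $2^d-1$ nodes with two children.

These nodes give distinct conflicts, because the trails after those conflicts are distinct. Counting the final conflict as well, the run learns at least $2^d$ clauses. This contradiction proves Theorem 1. ∎

## 7. Proof of Theorem 2

This section is independent of Sections 3–6 and uses fresh notation.

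A *regWRTI refutation* [7] is an ordered binary tree of clauses with the empty clause at the root. An inner node with pivot $x$ and children $C_0,C_1$ is labelled $(C_0\setminus\{x\})\cup(C_1\setminus\{\neg x\})$, even if the pivot is missing from a child. No pivot repeats along a path. Each leaf is a clause of $F$, or a clause derived earlier in post-order by an input resolution subtree.

In *pool resolution* [15], any earlier clause may be reused, and an inference whose pivot is missing from a premise returns such a premise.

After discarding unused clauses, we may assume that $F$ has at most $L$ clauses and $kL$ variables, with $L\ge2$. Constants may depend on $k$. We use freely that restricting a formula does not increase its resolution size.

### 7.1 Rounds

A **round** is a decision tree, traversed from left to right, that queries no variable twice on a path. Some leaves carry a resolution step. The path to such a leaf must falsify the conclusion and must not query the pivot. Both premises must be *known*, meaning that they belong to the formula or were concluded earlier, in this round or a previous one.

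An *$r$-round refutation* is a sequence of at most $r$ rounds after which the empty clause is known. Its size is the total number of nodes. A round is **closed** if the path to every leaf without a step falsifies a clause known when that leaf is visited.

It suffices to construct a single closed round for $F$ of polynomial size. To see this, label each leaf without a step by its falsified clause. Attach the two premises below every other leaf. Label the remaining nodes using either system's inference rule. Every label is falsified by its path, so the root is empty. Every reused clause was derived by one ordinary resolution step from two leaves, so it is an input lemma.

We use two simple observations. The first is related to the counters of [4, 7].

**Counters.** Suppose a derivation has at most $2^\lambda$ steps and avoids a set $Q$ of $\lambda$ variables. Then one round of size $O(L2^\lambda)$ performs it: query all of $Q$, and below the $i$th leaf follow one path falsifying the $i$th conclusion. This also works below a node whose path satisfies no conclusion and assigns no pivot and no variable of $Q$.

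**Transfer.** Let $z$ be a partial assignment falsifying a clause $E$. Suppose every clause $D$ of $H|_z$ has a known version $D\vee E_D$ with $E_D\subseteq E$. Take rounds for $H|_z$ that use no variable of $z$. Attach them, in order, below nodes whose paths falsify $E$ and query no variable used by these rounds. The same steps then remain valid, with side literals from $E$. In particular, a refutation yields a subclause of $E$, and a closed round stays closed.

### 7.2 Reserving disjoint clauses

Choose a constant $y$ such that $2^y\ge R$, where
$$M=(2k+2y+1)^k,\quad W=kM,\quad c=2^{k+1}k(W+2),\quad R=(5c)^4 .$$
This is possible because $R$ is polynomial in $y$.

Let $r_0=L(L+1)^M$. While $r_i>R$, put $K_i=\lceil\log_2r_i\rceil$ and $r_{i+1}=cK_i$. Since $K_i\le5r_i^{1/4}$, we have $r_{i+1}\le\sqrt{r_i}$. So the sequence stops at some $r_p\le R$, and $\sum_iK_i=O(\log L)$. Choose $\lambda=O(\log L)$ with
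$$2^\lambda\ge W(L+1)^M\,2^{\,k+y+c\lceil\log_2r_0\rceil}.$$

We want to reserve the following objects, on pairwise disjoint variables of $F$:

* clauses $A_0,\dots,A_{W+1}$ of $F$;
* $y$ further variables, which together with the variables of $A_0$ form a set $Y$;
* counters $Q_1,\dots,Q_{W+1}$, each of $\lambda$ variables;
* for each $i<p$, $K_i$ groups of $2N$ clauses of $F$. All these clauses have one common width $\kappa\geq 1$, and $N=2^\kappa-1$. Let $U_i$ be the set of variables in these $K_i$ groups.

If $F$ contains the empty clause, there is nothing to prove. Otherwise the reservation is possible whenever $F$ has $a\log L$ variable-disjoint clauses, for a suitable constant $a$.

If it does not, a maximal disjoint family gives $O(\log L)$ variables meeting every clause. Query them all. Each of the polynomially many restrictions is a $(k-1)$-CNF, and we finish by induction on $k$ and transfer.

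So assume the reservation has been made. Rename literals so that all reserved clauses are positive.

### 7.3 Eliminating $Y$

**Lemma 9.** There is a $W$-CNF $G$ with no variables from $Y$ and at most $(L+1)^M$ clauses such that:

(a) $G$ contains every clause of $F$ that avoids $Y$.

(b) Each $D\in G$ has a derivation from $F$ with at most $2^{|Y|}$ steps, in which all pivots lie in $Y$ and all literals outside $Y$ belong to $D$.

(c) $G$ has a resolution refutation with at most $r_0$ steps.

*Proof.* The *$Y$-part* of a clause consists of its literals over $Y$. There are at most $M$ possible $Y$-parts. Call $\mathcal S\subseteq F$ *admissible* if its clauses have distinct $Y$-parts and the union $E(\mathcal S)$ of their other literals is not tautological. There are at most $(L+1)^M$ admissible sets.

For each admissible $\mathcal S$ whose $Y$-parts are unsatisfiable, take a tree-like refutation of these parts with at most $2^{|Y|}$ steps. Applied to the full clauses, it derives a subclause of $E(\mathcal S)$. Put that subclause in $G$. This gives (a) and (b).

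For (c), we derive from $G$ a subclause of $E(\mathcal S)$ for every admissible $\mathcal S$, in order of decreasing $|\mathcal S|$. If the $Y$-parts are unsatisfiable, such a clause is already in $G$.

Otherwise let $z$ consist of an assignment to $Y$ satisfying these parts, together with $\neg E(\mathcal S)$. If $D\in F$ is not satisfied by $z$, then $\mathcal S\cup\{D\}$ is admissible and strictly larger. So we already have a subclause of
$$E(\mathcal S\cup\{D\})=D|_z\vee E(\mathcal S).$$
Replaying the refutation of $F|_z$ gives a subclause of $E(\mathcal S)$ in at most $L$ steps. Finally, $E(\emptyset)$ is empty. ∎

### 7.4 Reducing the number of rounds

**Lemma 10.** Let $i<p$, $U=U_i$ and $K=K_i$. Let $H$ be a restriction of $G$ that leaves $U$ and the counters unassigned. Suppose that for every $x\in\{0,1\}^U$, the formula $H|_x$ has a $2^K$-round refutation of size at most $s$ that does not use $U$. Then $H$ has a $cK$-round refutation of size at most $2^{|U|}s+L^{O(1)}$. Its additional queries involve only variables of $H$ and the counters.

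*Proof.* **Private leaves.** Consider the assignments $x\in\{0,1\}^U$ that satisfy all reserved clauses on $U$. We give each of them $2^K$ assignments $b\le x$, so that no $b$ is given to two different $x$. We use the modular-sum trick familiar from hat-guessing puzzles.

Identify the $N$ satisfying assignments of each reserved clause with $\mathbb Z_N$. On one group, $x$ is a tuple $(x_1,\dots,x_{2N})\in\mathbb Z_N^{2N}$. Exactly two indices $t\in[2N]$ satisfy
$$t\equiv x_1+\dots+x_{2N}\pmod N.$$
Choose one of them and set all variables of clause $t$ to 0. From the result we can recover $t$, the only falsified clause of the group, and then $x_t$ from the congruence. Making this choice in each of the $K$ groups gives the $2^K$ private assignments.

**Stages.** Let $Z(x)$ be the disjunction of the variables of $U$ that $x$ sets to 0. We maintain the following invariant: after stage $j$, a subclause of $Z(x)$ is known for every $x$ with at most $j$ ones. It holds for $j=0$ because of the reserved clauses. For $j=|U|$ it gives the empty clause.

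In stage $j\geq1$, consider all $x$ with $j$ ones for which no subclause of $Z(x)$ is yet known. Each of them satisfies all reserved clauses on $U$. For every variable $u$ with $x(u)=1$, the invariant provides a subclause of $Z(x)\vee u$, and this subclause must contain $u$.

For each $D\in H$ not satisfied by $x$, use these clauses to resolve away the negative $U$-literals of $D$. In at most $W$ steps we obtain $D|_x\vee E_D$ with $E_D\subseteq Z(x)$. This derivation mentions at most $W$ variables outside $U$, so it avoids one of the $W+1$ counters. Hence $W+1$ rounds of polynomial size perform all these derivations, for all $x$ and $D$.

In one more round, query all of $U$. For each $x$ under consideration, attach the rounds refuting $H|_x$ to its private leaves, in left-to-right order. Each such leaf $b$ falsifies $Z(x)$, since $b\le x$. By transfer, a subclause of $Z(x)$ becomes known.

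There are $|U|=2N\kappa K$ stages of $W+2$ rounds each, so at most $cK$ rounds in all. Each given refutation is used at most once. ∎

**Corollary 11.** For every assignment $z$ to the variables of $A_1,\dots,A_{W+1}$, the formula $G|_z$ has an $R$-round refutation of polynomial size that uses no variable of $z$ or $Y$.

*Proof.* We show by induction on $i$ that every further restriction assigning all of $U_i\cup\dots\cup U_{p-1}$ has an $r_i$-round refutation avoiding $Y$ and the assigned variables. For $i=0$, use Lemma 9(c) with one step per round. The induction step is Lemma 10. The final size is $2^{\sum_i|U_i|}L^{O(1)}=L^{O(1)}$. ∎

### 7.5 One closed round

For $j=1,\dots,W+1$ in turn, query the variables of $A_j$, placing the falsifying assignment leftmost. On all other branches, continue to the next value of $j$.

Below a node where $A_j$ is falsified, use the counter $Q_j$ and Lemma 9(b) to derive every clause of $G$ that avoids the variables of $A_j$ and $Q_j$ and is not satisfied by the path. All leaves there falsify $A_j$.

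A constant number of branches remain, each given by an assignment $z$ satisfying $A_1,\dots,A_{W+1}$. A clause of $G$ has width at most $W$, so it avoids both $A_j$ and $Q_j$ for some $j$. If $z$ does not satisfy it, it has therefore already been derived to the left of $z$.

Below $z$, query all of $Y$, beginning with the variables of $A_0$, so that the first $2^y\ge R$ leaves falsify $A_0$. Attach the rounds of Corollary 11 to these leaves. By transfer they derive a clause falsified by $z$, and this clause closes all remaining leaves below $z$.

The result is one closed round of polynomial size. Every part of the construction takes polynomial time, which proves Theorem 2. ∎

## 8. Remaining questions

Theorem 1 does not determine how many restarts CDCL needs to simulate resolution. Theorem 2 leaves open formulas of unbounded width, and the variant of pool resolution without degenerate inferences.
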